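\documentclass[12pt]{amsart}
\usepackage{amsfonts,latexsym,amsthm,amssymb}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\Abb}{{\mathbb{A}}}
\newcommand{\Cbb}{{\mathbb{C}}}
\newcommand{\Gm}{{\mathbb{G}_m}}
\newcommand{\Pbb}{{\mathbb{P}}}
\newcommand{\Qbb}{{\mathbb{Q}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cJ}{{\mathcal{J}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cV}{{\mathcal{V}}}
\newcommand{\cW}{{\mathcal{W}}}
\newcommand{\cY}{{\mathcal{Y}}}
\newcommand{\id}{{\mathrm{id}}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\ord}{ord}

\title{$K$-equivalences are stably compositions of flops}
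\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\varphi: V\dashrightarrow W$ be a birational map of nonsingular
complex projective varieties. We prove that $\varphi$ is a
$K$-equivalence if and only if $\varphi\times\id$ is a composition of
flops between suitable projective compactifications of $V\times\Abb^1$
and $W\times\Abb^1$. Thus Kawamata's factorization conjecture holds for
nonsingular varieties after adding one variable.

If the affine line is replaced by rank~2 bundles with trivial
determinant, the flops may be taken to be weighted ordinary flops of
orbifolds. This gives stable versions of both halves of the
DK conjecture: a $K$-equivalence yields an equivalence of derived
categories of the compactifications, and a $K$-inequality yields a fully
faithful functor.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}\label{intro}

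Many invariants are known to agree for $K$-equivalent varieties.
Aluffi's theorem \cite{Al} on total Chern classes is an example. Its
proof attaches to a common resolution $Z$ a class which depends only on
the Jacobian divisor, and which recovers the Chern class of either
variety. The geometric explanation expected for results of this kind is
that a $K$-equivalence is made of flops. In this note we prove a stable
form of this expectation. We attach to $Z$ a {\em variety\/} which
depends only on the Jacobian divisor, and from which flops lead to
either side.

Let $\varphi: V\dashrightarrow W$ be a birational map of nonsingular
complex projective varieties, and choose a nonsingular projective
variety $Z$ resolving it:
$$\xymatrix{
& Z \ar[ld]_v \ar[rd]^w \\
V \ar@{-->}[rr]^\varphi & & W
}$$
Let $K_V$, $K_W$, $K_Z$ be the divisors of one and the same rational
form $\eta$ of top degree. We write $V\ge_K W$ if $v^*K_V-w^*K_W$ is
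effective, and we call $\varphi$ a {\em $K$-equivalence\/} if this
divisor is zero, that is, if $v$ and $w$ have the same Jacobian ideal.
These conditions do not depend on $Z$. By a {\em flop\/} we mean the
flop of a small $K$-trivial contraction of relative Picard number~1,
between projective $\Qbb$-factorial terminal varieties.

\begin{theorem}\label{main}
The map $\varphi$ is a $K$-equivalence if and only if there are open
embeddings
$$V\times\Abb^1\subset \overline V\quad,\quad
W\times\Abb^1\subset \overline W$$
in projective $\Qbb$-factorial Gorenstein terminal varieties, such that
$\varphi\times\id:\overline V\dashrightarrow \overline W$ is a
composition of flops.
\end{theorem}

Kawamata conjectured that $\varphi$ itself is a composition of flops
(\cite{Ka17}, Conjecture~3.6). He proved this for threefolds in
\cite{Ka02}, and for varieties with nef canonical class in \cite{Ka08}.
Theorem~\ref{main} makes no assumption on the dimension or on the
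canonical class. Its proof also shows that nonsingular varieties can
acquire essentially any singularity under flops, in contrast with the
case of threefolds (\cite{Ko89}):

\begin{corol}\label{sing}
Let $V$ be any projective variety with $\Qbb$-factorial Gorenstein
terminal singularities. Then $V\times \Abb^1$ is an open subset of a
variety obtained from a nonsingular projective variety by a sequence of
flops.
\end{corol}

For this very reason the flops in Theorem~\ref{main} are hard to
describe. With one more variable and a twist, they can be made explicit,
and inequalities can be treated as well. For a divisor $\Delta$ on $V$,
let
$$V[\Delta]:=\Spec_V \Sym\big(\cO(-\Delta)\,z\oplus \cO(\Delta)\,y\big)
\quad.$$
This is the total space of $\cO(\Delta)\oplus\cO(-\Delta)$, viewed
through the coordinates $z,y$ as a birational model of
$V[0]=V\times\Abb^2$. A {\em projective orbifold\/} is a smooth proper
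Deligne--Mumford stack with trivial generic stabilizer and projective
coarse space. A {\em weighted ordinary flip\/} or {\em flop\/} replaces
a bundle of weighted projective spaces by another one over the same
base; the precise definition is in \S\ref{proofs}.

\begin{theorem}\label{second}
We have $V\ge_K W$ if and only if there are divisors $\Delta$ on $V$ and
$\Delta'$ on $W$, and open embeddings
$$V[\Delta]\subset\cV\quad,\quad W[\Delta']\subset \cW$$
in projective orbifolds, such that
$\varphi\times\id:\cV\dashrightarrow\cW$ is a composition of weighted
ordinary flips and flops. The map $\varphi$ is a $K$-equivalence if and
only if this can be achieved with weighted ordinary flops alone.
\end{theorem}

\begin{corol}\label{DK}
If $V\ge_K W$, then for these orbifolds there is a fully faithful functor
$D^b(\cW)\to D^b(\cV)$ between the bounded derived categories of
coherent sheaves. If $\varphi$ is a $K$-equivalence, they may be chosen
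so that $D^b(\cW)\cong D^b(\cV)$.
\end{corol}

The DK conjecture of Bondal--Orlov and Kawamata (\cite{BO};
\cite{Ka17}, Conjecture~1.2) asks for the conclusions of
Corollary~\ref{DK} with $V,W$ in place of $\cV,\cW$. Nantao Zhang and
Shizhuo Zhang have shown in \cite{ZZ} that the part on inequalities is
false in every dimension $\ge 3$, and that multiplying by a projective
space does not repair it. So some modification of the varieties is
necessary. Theorem~\ref{second} may also be compared with Chin-Lung
Wang's conjecture that a $K$-equivalence decomposes into ordinary flops
after a symplectic deformation (\cite{Wa}).

We should be clear about what is not proved here. We have no way to
cancel the additional variables, so our results do not settle any of
these conjectures for $V$ and $W$ themselves, nor Wang's conjecture that
$V$ and $W$ have isomorphic rational Chow motives. Also, we do not prove
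that the twists $\Delta,\Delta'$ or the orbifold points at infinity can
be avoided in Theorem~\ref{second}.

The tools are known ones. It is folklore that a standard flip or
blow-down of a variety becomes a flop of the total space of its
canonical bundle. Theorem~\ref{main} comes from applying this remark to
the {\em relative\/} canonical bundle of $Z$, which is the same over $V$
and over $W$, and then extracting flops from the minimal model program
of \cite{BCHM}, in the spirit of \cite{Ka08}. This is done in
\S\ref{basic}. Theorem~\ref{second} uses W{\l}odarczyk's birational
cobordisms (\cite{Wl}, \cite{AKMW}) and variation of quotients
(\cite{Th}), and Corollary~\ref{DK} then follows from the work of
Halpern-Leistner \cite{HL} and Ballard--Favero--Katzarkov \cite{BFK}.
As Kawamata points out in \S5 of \cite{Ka17}, the difficulty in using
cobordisms for the DK conjecture is that the canonical class goes up
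and down along them. In \S\ref{cobord} we construct a cobordism carrying
a divisor which moves monotonically from $K_V$ to $K_W$. In
\S\ref{proofs} the two new variables are used to turn this divisor into
the canonical class.

\section{The basic construction}\label{basic}

We work over $\Cbb$, and follow the terminology of \cite{KM}. We will
use the following result from \cite{BCHM} (Corollaries~1.4.2 and~3.9.2).
Let $(X,\Theta)$ be a $\Qbb$-factorial klt pair, projective over a
projective variety $V$, and assume that $\Theta$ and $K_X+\Theta$ are big
over $V$. Then some $(K_X+\Theta)$-minimal model program over $V$
terminates, and on its last model the transform of $K_X+\Theta$ is
semiample over $V$.

In this section $V$ is a projective variety with $\Qbb$-factorial
Gorenstein terminal singularities, and $v:Z\to V$ is a projective
resolution. Then
$$E:=K_Z-v^*K_V$$
is an effective integral exceptional divisor, and it contains every
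exceptional prime divisor of $v$. Let $t$ be the coordinate on $\Abb^1$,
and let $\pi:P\to Z$ be the $\Pbb^1$-bundle completing the line bundle
$$\Spec_Z\bigoplus_{j\ge 0}\cO(-jE)\,t^j\quad.$$
Thus $P$ is a nonsingular projective birational model of
$V\times\Abb^1$, determined by $Z$ and $E$ alone.

\begin{prop}\label{pre}
There is a sequence of flops
$P=P_0\dashrightarrow\dots\dashrightarrow P_r$ such that $P_r$ is
Gorenstein and the birational map $V\times\Abb^1\dashrightarrow P_r$ is
an open embedding.
\end{prop}

{\bf Notation:} $Z_0$ and $Z_\infty$ are the zero section and the
section at infinity of $P$. Strict transforms of divisors are denoted by
the same letters.

If $s$ is a local equation of $E$, then $st$ is a fiber coordinate on
$P$. Hence, computing $K_P$ with the form $\eta\wedge dt$,
\begin{equation}\label{divs}
\divi(t)=Z_0-Z_\infty-\pi^*E\quad,\quad K_P=\pi^*v^*K_V-2Z_\infty\quad.
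\end{equation}
In particular, the normal bundle of $Z_\infty\cong Z$ is $\cO(-E)$.

As $V$ is $\Qbb$-factorial, there is an effective exceptional divisor
$G$ such that $-G$ is $v$-ample (\cite{KM}, Lemma~2.62). Its support is
the exceptional locus of $v$, and equals the support of $E$. Fix an
integer $c>0$ such that $-cG-2E$ is $v$-ample. For rational
$\lambda\ge 0$, set
$$H_\lambda:=\lambda Z_0-\pi^*G\quad.$$

Say that a variety $Q$, projective over $V$, is {\em admissible\/} if it
is obtained from $P$ by flops over $V$ which are isomorphisms near
$Z_\infty$, and the pair $(Q,\frac12 Z_0)$ is klt. The second formula in
\eqref{divs} holds on such a $Q$, and shows that $K_Q$ is Cartier.

\begin{lemma}\label{step}
Let $Q$ be admissible, and assume that $H_\lambda$ is nef over $V$ on
$Q$. Then flops lead from $Q$ to an admissible variety on which
$H_{\lambda+1/(2c)}$ is semiample over $V$.
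\end{lemma}

\begin{proof}
Consider the divisor $N=cH_\lambda+2Z_\infty$ on $Q$, and let $C$ be a
curve mapping to a point of $V$. If $C\not\subset Z_\infty$, then
$N\cdot C\ge 0$ since $H_\lambda$ is nef. If $C\subset Z_\infty$, then
$N\cdot C=(-cG-2E)\cdot C>0$. Thus $N$ is nef over $V$. It is big over
$V$, as it has positive degree on the generic fiber $\Pbb^1$.

By \cite{KM}, Proposition~2.61, and Bertini's theorem, there is
therefore an effective $\Qbb$-divisor $N'\sim_{\Qbb,V}N$ such that
$(Q,\Theta)$ is klt, where $\Theta=\frac12Z_0+N'$. Put
$\mu=\lambda+1/(2c)$. By \eqref{divs},
$$K_Q+\Theta\ \sim_{\Qbb,V}\ -2Z_\infty+\tfrac12Z_0+cH_\lambda+2Z_\infty
=cH_\mu\quad.$$
Both $\Theta$ and $H_\mu$ are big over $V$. So a $(K_Q+\Theta)$-minimal
model program over $V$ ends with a model on which $H_\mu$ is semiample
over $V$. We show by induction that each of its steps is a flop, and is
an isomorphism near $Z_\infty$.

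Let $m>0$ be sufficiently large and divisible. On $P$, the base locus of
$mH_\mu$ over $V$ is contained in $Z_0$, because $-G$ is $v$-ample. It
is a proper subset of $Z_0$, because $mH_\mu$ has no base points on the
generic fiber. Thus this base locus misses $Z_\infty$ and contains no
divisor. The same is then true on any model over $V$ which is isomorphic
to $P$ in codimension~1 and near $Z_\infty$.

On such a model, the curves contracted by the next step are
$H_\mu$-negative, so they lie in the base locus. Hence the contraction
is small, and its exceptional locus misses $Z_\infty$. By \eqref{divs}
the canonical class is trivial on the contracted curves. So the step is
a flop; being small and crepant, it preserves terminal singularities.

Finally, the transform of $(Q,\Theta)$ on the last model is
$\Qbb$-factorial and klt, and it remains klt if we drop $N'$. So this
model is admissible.
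\end{proof}

\begin{proof}[Proof of Proposition~\ref{pre}]
Choose an integer $\ell\ge 1$ such that $(\ell-1)E\ge G$. The variety
$P$ is admissible, and $H_0$ is nef over $V$ on it. Applying
Lemma~\ref{step} $2c\ell$ times, we reach an admissible $P_r$ on which
$H_\ell$ is semiample over $V$. We obtain a projective birational
morphism
$$\rho:P_r\to \Proj_V \bigoplus_{m\ge 0}R_m\quad,$$
where $R_m$ is the push-forward of $\cO(mH_\ell)$ to $V$. Flops do not
change $R_m$, so we may compute it on $P$:
$$R_m=\bigoplus_{j=0}^{m\ell} v_*\cO(jE-mG)\;t^{-j}\quad.$$
Each sheaf $v_*\cO(jE-mG)$ is contained in $\cO_V$, since $E$ and $G$
are exceptional. It equals $\cO_V$ if $m=1$ and $j\in\{\ell-1,\ell\}$.
Invert the section $t^{-\ell}$ of $R_1$. The part of degree~0 of the
resulting algebra is contained in $\cO_V[t]$ and contains $\cO_V$ and
$t$, so it is $\cO_V[t]$. This exhibits $V\times\Abb^1$ as an open subset
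of the target of $\rho$.

It remains to see that $\rho$ is an isomorphism over this open subset.
Let $\Gamma$ be a prime divisor of $P_r$ whose image meets
$V\times\Abb^1$. Then $\ord_\Gamma t\ge 0$. View $\Gamma$ as a divisor on
$P$. By \eqref{divs}, it is neither $Z_\infty$ nor a component of
$\pi^*E$. So it meets $P\smallsetminus(Z_\infty\cup\Supp\pi^*E)$, which
is an open subset of $V\times\Abb^1$, and $\Gamma$ is not contracted by
$\rho$. Thus $\rho$ is small over the $\Qbb$-factorial variety
$V\times\Abb^1$, hence an isomorphism there (\cite{KM},
Corollary~2.63).
\end{proof}

This proves Corollary~\ref{sing}. For example, let $v$ be the blow-up of
a point on a nonsingular threefold. The exceptional plane in $Z_0$ has
normal bundle $\cO(-1)\oplus\cO(-2)$ in $P$, and flopping it is the
Francia flop of \cite{Ka17}, Example~4.2. It produces a point of type
$\frac12(1,1,1,1)$ at infinity.

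\begin{proof}[Proof of Theorem~\ref{main}]
If $\varphi$ is a $K$-equivalence, then $v$ and $w$ give the same
divisor $E$, and hence the same variety $P$ with the same function $t$.
By Proposition~\ref{pre}, flops lead from $P$ to a compactification
$\overline V$ of $V\times\Abb^1$, and also to a compactification
$\overline W$ of $W\times\Abb^1$. The inverse of a flop is a flop, and
the composition $\overline V\dashrightarrow P\dashrightarrow\overline W$
is $\varphi\times\id$.

Conversely, assume that $\varphi\times\id$ is a composition of flops.
Then the divisors of $\eta\wedge dt$ on $\overline V$ and on
$\overline W$ have the same pull-back to any nonsingular birational
model mapping to both. On $Z\times\Abb^1$ this says that
$v^*K_V=w^*K_W$.
\end{proof}

\section{A cobordism with a monotone divisor}\label{cobord}

From now on $V$ and $W$ are nonsingular. Let $\Gm$ act on the field
$\Cbb(V)(t)$ by scaling $t$. A rational function $f$ on a $\Gm$-variety
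has {\em degree\/} $d$ if $f(\lambda p)=\lambda^d f(p)$; so $t$ has
degree~1.

\begin{prop}\label{cob}
Assume that $V\ge_K W$. There are a nonsingular projective
$\Gm$-variety $B$ with function field $\Cbb(V)(t)$, divisors $D$ on $V$
and $D'$ on $W$, and an invariant divisor $L$ on $B$, with the following
properties.

---The line bundles
$$B_V=\Spec_V\bigoplus_{j\ge 0}\cO(jD)\,t^j\quad,\quad
B_W=\Spec_W\bigoplus_{j\ge 0}\cO(jD')\,t^{-j}$$
are open subsets of $B$;

---$L$ is the pull-back of $K_V$ on $B_V$, and of $K_W$ on $B_W$;

---at every point of $B$, $L$ has a homogeneous local equation of degree
$\ge 0$. If $\varphi$ is a $K$-equivalence, it has one of degree~$0$.
\end{prop}

\begin{proof}
We may choose effective very ample divisors $D$ on $V$ and $D'$ on $W$
whose complements are identified by $\varphi$ with the same open set
$U$. Indeed, start with effective ample divisors $D_0$, $D_0'$
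containing the loci where $\varphi$, $\varphi^{-1}$ are not local
isomorphisms, and add to a large multiple of each the strict transform
of the other. The effective divisor $v^*K_V-w^*K_W$ vanishes over $U$,
so after replacing $D'$ by a multiple we have
\begin{equation}\label{bound}
0\le v^*K_V-w^*K_W\le w^*D'\quad.
\end{equation}
Write $\Gamma(jD)$, $\Gamma(jD')$ for the spaces of global sections,
viewed inside $\cO(U)$. Choose an integer $e\ge 1$ such that
$\Gamma(2D')\subset\Gamma(eD)$ and $\Gamma(2D)\subset\Gamma(eD')$.
Consider the linear systems
$$\Lambda=\Gamma(D)\oplus\Gamma(2D)\,t\oplus\Cbb\,t^{e+1}\quad,\quad
\Lambda'=\Gamma(D')\oplus\Gamma(2D')\,t^{-1}\oplus\Cbb\,t^{-e-1}\quad.$$
Let $B_0$ be the normalization of the closure of the image of
$U\times\Gm$ in the product $\Pbb(\Lambda)\times\Pbb(\Lambda')$ of the
projective spaces with these coordinates.

{\em The two ends.\/} On $B_V$, the elements of $\Lambda$ are sections
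of the pull-back of $\cO(D)$. They define a closed embedding of $B_V$ in
the open subset of $\Pbb(\Lambda)$ where the coordinates $\Gamma(D)$ do
not all vanish. Indeed, for $0\ne s\in\Gamma(D)$, the ring of the affine
chart $s\ne 0$ of $B_V$ is generated by $\Gamma(D)/s$ and $s^2t/s$. By
the choice of $e$, the space $t^{e+1}\Lambda'$ consists of regular
functions on $B_V$, and it contains~1. So $\Lambda'$ defines a morphism
on $B_V$. It follows that $B_V$ is an open subset of $B_0$, and by
symmetry so is $B_W$.

{\em An open cover.\/} Let $O_V\subset B_0$ be the open set where the
coordinates $\Gamma(D)\oplus\Gamma(2D)t$ do not all vanish. As $D$ is
very ample, the rational map to $V$ is regular on $O_V$. Define
$O_W\to W$ in the same way. Let $\Omega_V$ be the open set where the
coordinate $t^{-e-1}$ of $\Lambda'$ does not vanish, and $\Omega_W$ the
open set where the coordinate $t^{e+1}$ of $\Lambda$ does not vanish.
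Then $B_V\subset\Omega_V$, $B_W\subset\Omega_W$, and
\begin{equation}\label{reg}
\Gamma(2D')\,t^e\subset\cO(\Omega_V)\quad,\quad
\Gamma(2D)\,t^{-e}\subset\cO(\Omega_W)\quad.
\end{equation}
A point outside $O_V$ lies in $\Omega_W$, and $t^{-e}=t/t^{e+1}$
vanishes there. Since $t^e$ is regular on $\Omega_V$, this gives
$\Omega_V\subset O_V$. Symmetrically, the complement of $O_W$ lies in
$\Omega_V$, and $\Omega_W\subset O_W$. Therefore
$$B_0=\Omega_V\cup O\cup\Omega_W\quad,\quad\text{where } O=O_V\cap O_W
\quad.$$

{\em The divisor.\/} On $O$, let $F$ be the pull-back of $K_V$ minus the
pull-back of $K_W$. By \eqref{bound} and normality, the Cartier divisor
$F$ is effective and bounded by the pull-back of $D'$. Consider the
invariant fractional ideals
$$\cJ_1=\cO(-F)+t^e\cO\quad,\quad \cJ_2=\cO+t^e\cO$$
on $O$. By \eqref{reg}, and since $\Gamma(2D')$ generates $\cO(2D')$,
\begin{equation}\label{ideals}
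(\cJ_1,\cJ_2)=\left\{\aligned
(\cO(-F),\ \cO)&\quad\text{on }O\cap\Omega_V\\
(t^e\cO,\ t^e\cO)\ &\quad\text{on }O\cap\Omega_W
\endaligned\right.\quad.
\end{equation}
Write $\cJ_i^{-1}=(\cO:\cJ_i)$. The ideal
$\cJ_1\cJ_1^{-1}\cJ_2\cJ_2^{-1}$ is the unit ideal on
$O\cap(\Omega_V\cup\Omega_W)$, so it extends by the unit ideal to $B_0$.
Blow it up, and let $B$ be an equivariant projective resolution of the
result which is an isomorphism over the nonsingular locus (\cite{Ko07},
Chapter~3). Then $B$ still contains $B_V$ and $B_W$. The pull-backs of
$\cJ_1$ and $\cJ_2$ are invertible, being factors of an invertible
ideal. Let $J_1$, $J_2$ be the divisors of their local generators.
Omitting pull-backs from the notation, define
$$L=\left\{\aligned
&K_V&&\text{over }\Omega_V\\
&K_W+J_1-J_2&&\text{over }O\\
&K_W&&\text{over }\Omega_W
\endaligned\right.\quad.$$
These definitions agree on the overlaps, by \eqref{ideals} and since
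$\Omega_V\cap\Omega_W\subset O$.

The divisors $K_V$, $K_W$, $F$ have local equations of degree~0. At a
point over $O$, the pull-back of $\cJ_1$ is generated either by a local
equation of $F$ or by $t^e$, and that of $\cJ_2$ either by $1$ or by
$t^e$. If $t^e$ generates the second, then it generates the first, as
$F$ is effective. So $J_1-J_2$ has a local equation of degree $0$ or
$e$. If $\varphi$ is a $K$-equivalence, then $F=0$ and $J_1=J_2$.
\end{proof}

\section{Proof of the second theorem}\label{proofs}

We recall the variation of quotients by $\Gm$; see \cite{Th}. Let $\Gm$
act faithfully on a nonsingular projective variety $Y$, with an ample
linearized line bundle $\cL$. For a fixed point $p$, let $\mu(p)=d/m$,
where $d$ is the degree of a homogeneous section of $\cL^m$ which does
not vanish at $p$. This number depends only on the fixed component
containing $p$; such numbers are the {\em critical values}. For any
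$p\in Y$, let $p_0$ and $p_\infty$ be the limits of $\lambda p$ as
$\lambda\to 0$ and $\lambda\to\infty$. Then $\mu(p_0)$ and
$\mu(p_\infty)$ are the least and the greatest ratio $d/m$ among the
homogeneous sections which do not vanish at $p$, and they differ unless
$p$ is fixed. For $\theta\in\Qbb$, let
$$Y^\theta=\{p\in Y : \mu(p_0)\le\theta\le\mu(p_\infty)\}\quad,\quad
\cY^\theta=[Y^\theta/\Gm]\quad.$$
If $\theta$ lies between the extreme critical values and is not
critical, then $\cY^\theta$ is a projective orbifold.

Let $\theta$ be a critical value, and let $S$ be a fixed component with
$\mu(S)=\theta$. Split its normal bundle as $N_S^+\oplus N_S^-$
according to the sign of the degrees of local coordinates. Let
$n_S^\pm$ be the sum of the absolute values of the degrees occurring in
$N^\pm_S$. For small $\epsilon>0$, the map
$\cY^{\theta-\epsilon}\dashrightarrow\cY^{\theta+\epsilon}$ replaces the
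weighted projective bundle $\Pbb(N^-_S)$ by $\Pbb(N^+_S)$, for each such
$S$. Assume that all the bundles $N_S^\pm$ have rank at least~2 and that
$n_S^+\le n_S^-$ for all these $S$. We then call the map a {\em weighted
ordinary flop\/} if equality always holds, and a {\em weighted ordinary
flip\/} otherwise. When all nonzero degrees are $\pm1$, these are the
usual ordinary flops and flips, possibly with disconnected center.

Such a map is \'etale locally toric. Its two sides have a common
weighted blow-up, whose exceptional divisor over $S$ has log discrepancy
$n_S^+$ over $\cY^{\theta-\epsilon}$ and $n_S^-$ over
$\cY^{\theta+\epsilon}$. Hence
$\cY^{\theta-\epsilon}\ge_K\cY^{\theta+\epsilon}$, and a weighted
ordinary flop is a $K$-equivalence.

\begin{proof}[Proof of Theorem~\ref{second}]
Assume that $V\ge_K W$, and take $B$, $L$, $D$, $D'$ from
Proposition~\ref{cob}. Let $K_B$ be the divisor of $\eta\wedge dt/t$.
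Consider the $\Pbb^2$-bundle
$$Y=\Proj_B\Sym\big(\cO\,u_0\oplus\cO\,u_1\oplus\cO(L-K_B)\,u_2\big)
\quad,$$
and lift the action to $Y$ by giving $u_0,u_1,u_2$ the degrees $0,k,-k$.
Here $k$ is a positive integer, to be chosen large. Let $\cA$ be an
ample linearized line bundle on $B$ such that $\cA(L-K_B)$ is ample as
well. Then $\cL=\cO_Y(1)\otimes\cA$ is ample. Note that $k$ affects only
the action, and not $Y$ or the ampleness of $\cL$.

{\em The critical values.\/} Write $\mu_B$ for the function $\mu$ of
$(B,\cA)$. The zero sections $V\subset B_V$ and $W\subset B_W$ contain
the limits $b_0$ and $b_\infty$ of a general point $b$. So they are the
source and the sink of $B$, and every other fixed component $S$ of $B$
satisfies
$$\mu_B(V)<\mu_B(S)<\mu_B(W)$$
and has normal directions of both signs.

Let $S$ be any fixed component of $B$, and let $d_S$ be the degree of a
homogeneous local generator of $\cO(L-K_B)$ at a point of $S$. For $k$
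large, the three summands have distinct degrees $0$, $k$, $d_S-k$ along
$S$. The fixed components of $Y$ over $S$ are then three copies of $S$,
with critical values
$$\mu_B(S)\quad,\quad \mu_B(S)+k\quad,\quad \mu_B(S)+d_S-k\quad.$$
Take $k$ so large that the last two always lie outside the interval
$[\mu_B(V),\mu_B(W)]$. Let $\theta_V$ be slightly larger than
$\mu_B(V)$, let $\theta_W$ be slightly smaller than $\mu_B(W)$, and set
$$\cV=\cY^{\theta_V}\quad,\quad\cW=\cY^{\theta_W}\quad.$$
The fixed components met in going from $\theta_V$ to $\theta_W$ are the
components $S\ne V,W$ of the fixed locus of the section
$\{u_1=u_2=0\}\cong B$.

{\em The wall crossings.\/} Let $Y^\circ=\{u_0\ne0\}$ and
$\zeta_i=u_i/u_0$. If $g$ and $\kappa$ are local equations of $L$ and
$K_B$, then $\zeta_1$ and $(\kappa/g)\zeta_2$ are fiber coordinates on
$Y^\circ$. So the invariant rational form
$$\Omega=\eta\wedge\frac{dt}t\wedge d\zeta_1\wedge d\zeta_2$$
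has divisor $K_B+(L-K_B)=L$ on $Y^\circ$. At a point of one of our
components $S$, choose $g$ homogeneous, as in Proposition~\ref{cob}.
Then $\Omega/g$ is a homogeneous generator of the canonical bundle. Its
degree is the sum of the degrees of a system of homogeneous local
coordinates, so
$$n_S^+-n_S^-=-\deg g\le 0\quad,$$
with equality if $\varphi$ is a $K$-equivalence. Each of $N_S^+$,
$N_S^-$ contains at least one direction tangent to $B$ and one fiber
direction, so it has rank at least~2. Hence $\cV\dashrightarrow\cW$ is a
composition of weighted ordinary flips and flops, and of flops alone if
$\varphi$ is a $K$-equivalence.

{\em The open subsets.\/} The functions $z=\zeta_1t^{-k}$ and
$y=\zeta_2t^k$ are invariant, and identify the function field of every
quotient with $\Cbb(V)(z,y)$. In these coordinates the map
$\cV\dashrightarrow\cW$ is $\varphi\times\id$.

Let $p\in Y^\circ$ lie over a point $b\in B_V\smallsetminus V$. If $s$
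is a homogeneous section of $\cA^m$ not vanishing at $b$, then $su_0^m$
is a section of $\cL^m$ of the same degree not vanishing at $p$.
Therefore
$$\mu(p_0)\le\mu_B(b_0)=\mu_B(V)<\theta_V<\mu_B(b_\infty)
\le\mu(p_\infty)\quad,$$
and $p\in Y^{\theta_V}$. Now $B_V\smallsetminus V$ is a $\Gm$-torsor over
$V$, with fiber coordinate $t/d$, where $d$ is a local equation of $D$.
On this torsor both $K_B$ and $L$ are the pull-back of $K_V$. So the
quotient of the part of $Y^\circ$ lying over it is the vector bundle on
$V$ with local fiber coordinates
$$\zeta_1(t/d)^{-k}=d^kz\quad,\quad \zeta_2(t/d)^k=d^{-k}y\quad.$$
This shows that $V[kD]$ is an open substack of $\cV$. At the other end
the fiber coordinate is $1/(td')$, with $d'$ a local equation of $D'$,
and the same argument shows that $W[-kD']$ is an open substack of $\cW$.

Conversely, assume that $\Delta$, $\Delta'$, $\cV$, $\cW$ are as in the
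statement, so that $\cV\ge_K\cW$. Choose a divisor $M$ on $Z$ with
$M\ge\pm v^*\Delta$ and $M\ge \pm w^*\Delta'$. Then
$$T=\Spec_Z\Sym\big(\cO(M)\,z\oplus\cO(M)\,y\big)$$
maps birationally to $V[\Delta]$ and to $W[\Delta']$. On these two
varieties the divisor of $\eta\wedge dz\wedge dy$ is the pull-back of
$K_V$ and of $K_W$, respectively. So the pull-back of $v^*K_V-w^*K_W$ to
$T$ is effective, and it is zero if only flops occur. As $T\to Z$ is
smooth and surjective, the same holds on $Z$.
\end{proof}

Corollary~\ref{DK} is now a consequence of the description of derived
categories of quotients by `windows' (\cite{HL}, Theorem~2.10 and \S4;
see also \cite{BFK}). In our situation it reads as follows. Let $\theta$
be one of the critical values between $\theta_V$ and $\theta_W$. Let
$\mathbf G^\pm\subset D^b(\cY^\theta)$ be the full subcategory of those
complexes whose derived restriction to each fixed component
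$S\subset Y^\theta$ has weights in the interval $[0,n_S^\pm)$. Then
restriction gives equivalences
$$\mathbf G^-\cong D^b(\cY^{\theta-\epsilon})\quad,\quad
\mathbf G^+\cong D^b(\cY^{\theta+\epsilon})\quad.$$
We have shown that $n_S^+\le n_S^-$, so $\mathbf G^+\subset\mathbf G^-$,
with equality if $\varphi$ is a $K$-equivalence. Composing these
inclusions over all the critical values gives the fully faithful functor
$D^b(\cW)\to D^b(\cV)$, which is an equivalence in the latter case.

\begin{thebibliography}{AKMW}

\bibitem[AKMW]{AKMW} D.~Abramovich, K.~Karu, K.~Matsuki,
J.~W{\l}odarczyk, {\em Torification and factorization of birational
maps}, J. Amer. Math. Soc. 15 (2002), 531--572.

\bibitem[Al]{Al} P.~Aluffi, {\em Chern classes of birational varieties},
Int. Math. Res. Not. 2004, 3367--3377.

\bibitem[BFK]{BFK} M.~Ballard, D.~Favero, L.~Katzarkov, {\em Variation
of geometric invariant theory quotients and derived categories},
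J. Reine Angew. Math. 746 (2019), 235--303.

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan,
{\em Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem[BO]{BO} A.~Bondal, D.~Orlov, {\em Derived categories of
coherent sheaves}, Proceedings of the ICM (Beijing, 2002), Vol.~II,
47--56.

\bibitem[HL]{HL} D.~Halpern-Leistner, {\em The derived category of a GIT
quotient}, J. Amer. Math. Soc. 28 (2015), 871--912.

\bibitem[Ka02]{Ka02} Y.~Kawamata, {\em $D$-equivalence and
$K$-equivalence}, J. Differential Geom. 61 (2002), 147--171.

\bibitem[Ka08]{Ka08} Y.~Kawamata, {\em Flops connect minimal models},
Publ. Res. Inst. Math. Sci. 44 (2008), 419--423.

\bibitem[Ka17]{Ka17} Y.~Kawamata, {\em Birational geometry and derived
categories}, arXiv:1710.07370.

\bibitem[Ko89]{Ko89} J.~Koll\'ar, {\em Flops}, Nagoya Math. J. 113
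(1989), 15--36.

\bibitem[Ko07]{Ko07} J.~Koll\'ar, {\em Lectures on resolution of
singularities}, Annals of Mathematics Studies 166, Princeton University
Press, 2007.

\bibitem[KM]{KM} J.~Koll\'ar, S.~Mori, {\em Birational geometry of
algebraic varieties}, Cambridge Tracts in Mathematics 134, Cambridge
University Press, 1998.

\bibitem[Th]{Th} M.~Thaddeus, {\em Geometric invariant theory and
flips}, J. Amer. Math. Soc. 9 (1996), 691--723.

\bibitem[Wa]{Wa} C.-L.~Wang, {\em $K$-equivalence in birational
geometry}, arXiv:math/0204160.

\bibitem[W{\l}]{Wl} J.~W{\l}odarczyk, {\em Birational cobordisms and
factorization of birational maps}, J. Algebraic Geom. 9 (2000),
425--449.

\bibitem[ZZ]{ZZ} N.~Zhang, S.~Zhang, {\em Counterexamples to the
inequality part of the DK conjecture in every dimension at least three},
arXiv:2612.01502.

\end{thebibliography}

\end{document}
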